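# What can be learned at the spectral threshold? Critical Bayes estimation in the spiked Wigner model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Bayesian estimation of a rank-one signal in an $N\times N$ Gaussian Wigner matrix when the signal strength is within $O(N^{-1/3})$ of the spectral threshold. For i.i.d. priors with finite moments and a non-degenerate continuous phase transition, we find the scaling limit of the posterior overlaps and the leading correction to the minimum mean squared error. The limit depends on the prior only through its squared third moment $\kappa^2$, and different values of $\kappa^2\in[0,2)$ give different limits. Rotation-equivariant estimators attain the optimal correction if and only if $\kappa=0$. In general it is attained, to any accuracy, from finitely many top eigenvalues and eigenvectors and the empirical third moments of these eigenvectors.

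## 1. Introduction

### 1.1. Motivation

A basic model of principal component analysis is
$$A=\frac{\theta}{N}\,xx^{\mathsf T}+W, \tag{1.1}$$
where $x\in\mathbb R^N$ has i.i.d. coordinates drawn from a centered prior $P$ of unit variance and $W$ is a Gaussian Wigner matrix. The top eigenvector of $A$ is macroscopically correlated with $x$ exactly when $\theta>1$. This is the phase transition named after Baik, Ben Arous and Péché [3].

For many priors no estimator does better than chance when $\theta<1$. The passage from impossible to possible estimation then takes place in a shrinking window around $\theta=1$. The eigenvalues in this window are well understood. We ask how well the signal can be estimated there, which features of the prior matter, and whether spectral methods are optimal.

### 1.2. Model and results

We take $\theta=1+\tau N^{-1/3}$ with $\tau\in\mathbb R$ fixed, and write $\kappa$ for the third moment of $P$. Theorem 4.3 shows that the overlaps between posterior samples are of order $N^{-1/3}$ and converge after rescaling, together with all their moments. The limit is the posterior of an explicit infinite-dimensional inference problem, which we call the *cubic Airy experiment*. Its unknown is the sequence of limiting projections of $x$ on the top eigenvectors. Its data are the limiting eigenvalues and a noisy copy of $\kappa/\sqrt6$ times the third tensor power of the unknown.

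In particular, the normalized minimum mean squared errors for $x$ and for $xx^{\mathsf T}$ are
$$1-\bigl(\mathfrak m_1(\tau,\kappa)+o(1)\bigr)N^{-1/3}\qquad\text{and}\qquad 1-\bigl(\mathfrak m_2(\tau,\kappa)+o(1)\bigr)N^{-2/3},$$
where both constants are strictly increasing in $\kappa^2$. Theorem 4.5 gives polynomial-time estimators that come arbitrarily close to these constants.

### 1.3. Statistical contributions

For fixed $\theta$, the limiting error was found by Deshpande, Abbe and Montanari [12], Barbier et al. [5], and Lelarge and Miolane [17]. At a continuous transition these results say only that the overlap tends to zero. El Alaoui, Krzakala and Jordan [14] obtained the order $N^{-1/2}$ of the overlap and finite-size corrections strictly below the threshold. Their corrections diverge as $\theta\to1$. Lesieur, Krzakala and Zdeborová [18] observed that $\kappa^2>2$ forces a discontinuous transition.

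The closest results at criticality concern spin glasses. Johnstone, Klochkov, Onatski and Pavlyshyn [16] found the fluctuations of the free energy for spherical spins. Du and Huang [13] proved that the overlap of the Ising and spherical Sherrington–Kirkpatrick models at the critical temperature has order $N^{-1/3}$, and they identified its limit. Cheng, Liu, Shao and Xu [11] extended the underlying comparison between the cube and the sphere to a window of temperatures. In [11, 13] there is no planted signal, the spins are symmetric, and the limit is the spherical one.

We treat the planted model throughout the window and for general priors. To our knowledge, even the order of the overlap was not known in this generality. The spherical answer turns out to be wrong for every prior with $\kappa\neq0$ in our class.

### 1.4. Mathematical contributions

The proof has two main new steps. The first is a sharp bound on all moments of the overlap. We combine Talagrand's cavity method [20], used for this model in [14], with an elementary inequality for symmetric tensors. This gives a differential inequality in an auxiliary field, whose solutions blow up unless the overlap is $O(N^{-1/3})$. Differential inequalities in a field go back to Aizenman and Barsky [1], and the use of a Gaussian field to reduce posterior correlations is familiar from stochastic localization [15].

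The second step is an exchange principle. Replacing one coordinate of $x$ by a Gaussian has the same effect, up to $O(N^{-4/3})$, as removing a small amount of a spiked tensor observation of order three. After $N$ compensated replacements the prior is rotation invariant, and its skewness survives as a tensor observation.

The rotation-invariant model is analyzed through the Airy–Green function of Bykhovskaya, Gorin and Sodin [9]. Bao, Wang and Zhu [4] expressed critical eigenvector overlaps through the derivative of this function. As in [13], we represent a spherical Gibbs measure as a conditioned Gaussian vector.

### 1.5. Outline of the paper

Section 2 sets up the model and Section 3 constructs the estimators. Section 4 defines the limit and states the theorems. Section 5 lists the cases left open and Section 6 concludes. The proofs occupy Appendices A and B.

## 2. The spiked Wigner model with a prior

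In (1.1), $W$ is symmetric and independent of $x$, with independent entries $W_{ij}\sim\mathcal N(0,1/N)$ for $i<j$ and $W_{ii}\sim\mathcal N(0,2/N)$. The prior $P$ has mean $0$, variance $1$, third moment $\kappa$, and finite moments of all orders.

We write $\langle\cdot\rangle$ for posterior expectation. *Replicas* $x^1,x^2,\dots$ are conditionally independent samples from the posterior. By Bayes' rule, any one of them may be replaced by $x$ without changing the joint law. For $a\ne b$ put
$$R_{ab}=\frac{x^a\cdot x^b}{N},\qquad Q_{ab}=N^{1/3}R_{ab}.$$
We measure an estimator $\widehat X$ of $x^{\otimes k}$ by its improvement over the zero estimator,
$$\operatorname{Gain}_k(\widehat X)=N^{-k}\Bigl(\mathbb E\|x^{\otimes k}\|^2-\mathbb E\|x^{\otimes k}-\widehat X\|^2\Bigr),$$
where $\|\cdot\|$ is the Euclidean norm on tensors. The posterior mean has the largest gain, equal to $\mathbb E R_{12}^k$.

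Let $X\sim P$ and $g\sim\mathcal N(0,1)$ be independent. Let $\psi_P(r)$ be the Kullback–Leibler divergence of the law of $\sqrt r X+g$ from the law of $g$. As we check in Section 7.1,
$$\psi_P(r)=\frac{r^2}{4}-\frac{2-\kappa^2}{12}\,r^3+O(r^4). \tag{2.1}$$
The following known result explains our assumption. It is not used in the proofs.

**Proposition** ([5, 17]). *For every fixed $\theta>0$ outside a countable set, $\psi_P(\theta^2q)-\theta^2q^2/4$ has a unique maximizer $q_*\ge0$, and $\mathbb ER_{12}^2\to q_*^2$.*

**Assumption 2.1.** We have $\kappa^2<2$, and $\psi_P(r)<r^2/4$ for $0<r\le1$.

**Remark 2.2.** If $\psi_P(r)>r^2/4$ for some $r$, as happens when $\kappa^2>2$, then the overlap is already macroscopic for some $\theta<1$. Hence Assumption 2.1 is necessary for our conclusions, apart from the cases of equality.

Lemma 7.2 verifies the assumption for the Gaussian prior and for every two-point prior with masses $p,1-p$ such that $p(1-p)>1/6$. This is the range in which a continuous transition is predicted for two unbalanced communities [5, 10]. These priors realize every $\kappa^2\in[0,2)$.

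From now on $\theta=1+\tau N^{-1/3}$ and $N$ is large.

## 3. Construction of the estimators

Let $\lambda_1>\lambda_2>\cdots$ be the eigenvalues of $A$. Let $u_1,u_2,\dots$ be unit eigenvectors, with signs chosen by independent fair coins that we count as part of the data. Set
$$\mathfrak b_j^N=N^{2/3}(\lambda_j-2),\qquad z_j=N^{-1/3}\,u_j\cdot x .$$
The $\mathfrak b^N_j$ are observed and the $z_j$ are not. For replicas we have $Q_{ab}=\sum_j z_j^az_j^b$.

**Procedure 3.1.** Fix $K$ and a bounded continuous function $f$ with values in $(\mathbb R^K)^{\otimes k}$.

1. For $1\le i\le N$ form the vector $w_i=\sqrt N\,(u_1(i),\dots,u_K(i))$.
2. Compute
$$\widehat T=\frac1{\sqrt{6N}}\sum_{i=1}^N H(w_i),\qquad H(w)_{jlm}=w(j)w(l)w(m)-w(j)\mathbf 1_{l=m}-w(l)\mathbf 1_{j=m}-w(m)\mathbf 1_{j=l}.$$
3. Output
$$\widehat X=N^{k/3}\sum_{j_1,\dots,j_k\le K}f_{j_1\dots j_k}\bigl(\mathfrak b^N_1,\dots,\mathfrak b^N_K,\widehat T\bigr)\,u_{j_1}\otimes\cdots\otimes u_{j_k}.$$

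Each top eigenvector contains a multiple of $x$ of relative size $N^{-1/6}$. Its cube has size $N^{-1/2}$, which matches the sampling error of an empirical third moment. Lemma 8.4 makes this precise: $\widehat T$ is asymptotically $\frac{\kappa}{\sqrt6}(z_1,\dots,z_K)^{\otimes3}$ plus Gaussian noise. We will take $f$ to approximate a posterior mean in the limiting problem.

## 4. Asymptotics through the cubic Airy experiment

### 4.1. Definition of the experiment

Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the Airy$_1$ point process, and let $\chi_1,\chi_2,\dots$ be independent standard Gaussians. Write the eigenvalues of $W$ as $2+N^{-2/3}\mathfrak a_j^N$, in decreasing order.

**Proposition** ([9, Theorem 4.1 and Appendix A]). *Almost surely $\mathfrak a_j\sim-(3\pi j/2)^{2/3}$, the limit*
$$\mathcal G(w)=\lim_{t\to\infty}\Bigl[\sum_{j:\,\mathfrak a_j>-t}\frac{\chi_j^2}{w-\mathfrak a_j}-\frac2\pi\sqrt t\Bigr]$$
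*exists locally uniformly away from the $\mathfrak a_j$, and $\mathcal G(w)+\sqrt w\to0$ as $w\to+\infty$. The random functions*
$$\mathcal G_N(w)=\sum_{j\le N}\frac{\chi_j^2}{w-\mathfrak a_j^N}-N^{1/3}$$
*can be coupled with $\mathcal G$ so that, almost surely, each $\mathfrak a^N_j\to\mathfrak a_j$ and $\mathcal G_N\to\mathcal G$ locally uniformly away from the $\mathfrak a_j$.*

The function $\mathcal G$ decreases from $+\infty$ to $-\infty$ between consecutive poles and on $(\mathfrak a_1,\infty)$. The solutions of $\mathcal G(w)=-\tau$ therefore satisfy $\mathfrak b_1>\mathfrak a_1>\mathfrak b_2>\mathfrak a_2>\cdots$.

**Definition 4.1.** In the *cubic Airy experiment* with parameters $(\tau,\kappa)$, the unknown is the sequence
$$y_j=\pm|\mathcal G'(\mathfrak b_j)|^{-1/2},\qquad j\ge1,$$
with independent fair signs. The data are $\mathfrak b=(\mathfrak b_j)_{j\ge1}$ and
$$T_{jlm}=\frac{\kappa}{\sqrt6}\,y_jy_ly_m+g_{jlm},\qquad j,l,m\ge1,$$
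where the $g_{jlm}$ are further independent standard Gaussians. Replicas $y^1,y^2,\dots$ are conditionally independent samples from the law of $y$ given $(\mathfrak b,T)$.

**Proposition 4.2.** *Let $\tau\in\mathbb R$ and $\kappa^2<2$. For $a\ne b$ the series $\mathcal Q_{ab}=\sum_jy_j^ay_j^b$ converges in every $L^p$, $p<\infty$. The law of the array $(\mathcal Q_{ab})$ depends only on $\tau$ and $\kappa^2$. For each $k\ge1$,*
$$\mathfrak m_k(\tau,\kappa)=\mathbb E\,\mathcal Q_{12}^k$$
*is strictly increasing in $\kappa^2$. At $\kappa=0$ it vanishes for odd $k$ and is positive for even $k$.*

### 4.2. Discussion of the definition

The points $\mathfrak b_j$ are the critical eigenvalue limit of Bloemendal and Virág [7]. The unknown has infinite length: $\sum_jy_j^2=\infty$ almost surely, by Lemma 8.2. The convergence of $\mathcal Q_{12}$ thus relies on cancellations.

Formally, observing $T$ reweights the law of $y$ given $\mathfrak b$ by the exponential of a Gaussian field with covariance $\kappa^2(y\cdot y')^3/6$. This covariance is infinite on the diagonal, as in Gaussian multiplicative chaos; compare Shamov's description by randomized shifts [19]. Defining the limit by conditioning avoids any appeal to that theory.

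### 4.3. Universal asymptotics for the posterior

**Theorem 4.3.** *Under Assumption 2.1, for every $\tau\in\mathbb R$ and $n\ge2$,*
$$(Q_{ab})_{1\le a<b\le n}\longrightarrow(\mathcal Q_{ab})_{1\le a<b\le n}$$
*in distribution and with all joint moments.*

Since $\mathbb E|x|^4=N^2+O(N)$, we obtain the following.

**Corollary 4.4.** *Under Assumption 2.1,*
$$\frac1N\,\mathbb E\bigl|x-\mathbb E[x\mid A]\bigr|^2=1-\frac{\mathfrak m_1(\tau,\kappa)+o(1)}{N^{1/3}},\qquad
\frac1{N^2}\,\mathbb E\bigl\|xx^{\mathsf T}-\mathbb E[xx^{\mathsf T}\mid A]\bigr\|^2=1-\frac{\mathfrak m_2(\tau,\kappa)+o(1)}{N^{2/3}}.$$

Call an estimator *equivariant* if $\widehat X(OAO^{\mathsf T})=O^{\otimes k}\widehat X(A)$ for all orthogonal $O$. For $k=2$ this includes every rule that keeps the eigenvectors of $A$ and modifies the eigenvalues as a function of the spectrum.

**Theorem 4.5.** *Let Assumption 2.1 hold, and fix $\tau\in\mathbb R$ and $k\ge1$.*

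1. *For every $\varepsilon>0$ there are $K$ and $f$, depending only on $(\tau,\kappa,k,\varepsilon)$, for which Procedure 3.1 satisfies $\lim_N N^{k/3}\operatorname{Gain}_k(\widehat X)\ge\mathfrak m_k(\tau,\kappa)-\varepsilon$.*
2. *The largest gain of an equivariant estimator is $(\mathfrak m_k(\tau,0)+o(1))N^{-k/3}$. It matches the Bayes constant if and only if $\kappa=0$.*

## 5. Extensions

Our results do not cover the cases of equality in Assumption 2.1. At $\kappa^2=2$ the cubic term in (2.1) vanishes and the proof of Proposition 7.4 fails, so a different scaling may appear. We also do not treat non-Gaussian noise or signals of higher rank. For higher rank, it is natural to conjecture that the third cumulant tensor of the prior takes the place of $\kappa$.

## 6. Conclusion

In the critical window, a single number $\kappa^2$ summarizes the prior. It measures information that lies in the coordinates of the top eigenvectors and that equivariant methods cannot use. The third moments of finitely many eigenvectors recover the resulting gain to any prescribed accuracy.

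## 7. Appendix A: Overlap bounds and exchange of the prior

Throughout, $\delta=N^{-1/3}$. Constants may depend on $P$, $\tau$, fixed exponents and fixed test functions. A quantity is *negligible* if it is $O(N^{-D})$ for every $D$.

### 7.1. Gaussian channels

Let $x$ be a random vector with all moments finite, about which some data may already be observed. A *channel* is a further observation $\Phi(x)+g$, where $g$ is an independent standard Gaussian vector and $\Phi$ is a polynomial map. Its coefficients may be bounded functions of the earlier data.

The *kernel* of the channel is $\Gamma(x,x')=\Phi(x)\cdot\Phi(x')$, and we write $\Gamma_{ab}=\Gamma(x^a,x^b)$. The law of the replicas depends on $\Phi$ only through $\Gamma$. Independent channels add their kernels, and products of kernels are kernels. The matrix $A$ is a channel with kernel $N\theta^2R^2/2$, where $R=x\cdot x'/N$.

The next lemma collects standard facts.

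**Lemma 7.1.** *(i) For any kernel, $\mathbb E\Gamma_{12}=\mathbb E|\langle\Phi\rangle|^2$ is nonnegative and does not decrease when more data are observed.*

*(ii) Let $\mathbb E_t$ denote expectation after adding a channel with kernel $t\Gamma$. If $F$ is a function of $n$ replicas and of the earlier data, bounded by a polynomial in the replicas, then*
$$\frac{d}{dt}\mathbb E_tF=\mathbb E_t[F\,\mathcal D_n\Gamma],\qquad 
\mathcal D_n\Gamma=\sum_{a<b\le n}\Gamma_{ab}-(n-1)\sum_{a\le n}\Gamma_{a,n+1}+\binom n2\Gamma_{n+1,n+2}. \tag{7.1}$$

*Proof.* Part (i) is Jensen's inequality. For (ii), observe the path $Y_t=t\Phi(x)+B_t$, with $B$ a Brownian motion. Let $Z_t=\langle e^{\Phi\cdot Y_t-t|\Phi|^2/2}\rangle_0$, and let $\pi_t=e^{\Phi\cdot Y_t-t|\Phi|^2/2}/Z_t$ be the posterior density. The innovation $\widetilde B_t=Y_t-\int_0^t\langle\Phi\rangle_s\,ds$ is a Brownian motion, and Itô's formula gives
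$$d\pi_t=\pi_t\,(\Phi-\langle\Phi\rangle_t)\cdot d\widetilde B_t,\qquad d\log Z_t=\langle\Phi\rangle_t\cdot d\widetilde B_t+\tfrac12|\langle\Phi\rangle_t|^2dt. \tag{7.2}$$
The product $\prod_{a\le n}\pi_t(x^a)$ therefore has relative drift $\sum_{a<b}(\Phi(x^a)-\langle\Phi\rangle_t)\cdot(\Phi(x^b)-\langle\Phi\rangle_t)$. Writing the means with two extra replicas gives (7.1). The moment assumption makes the stochastic integrals martingales. ∎

Higher derivatives follow by iteration. For example, the second is $\mathbb E_t[F\,\mathcal D_n\Gamma\,\mathcal D_{n+2}\Gamma]$. By (7.2), we also have $\frac d{dt}\mathbb E\log Z_t=\frac12\mathbb E_t\Gamma_{12}$.

If $X^1,X^2,\dots$ are i.i.d. with law $P$ and $e_{ab}=X^aX^b$, then for pairs of distinct indices $\alpha,\beta,\gamma$,
$$\mathbb Ee_\alpha=0,\qquad \mathbb Ee_\alpha e_\beta=\mathbf 1_{\alpha=\beta},\qquad 
\mathbb Ee_\alpha e_\beta e_\gamma=\begin{cases}\kappa^2,&\alpha=\beta=\gamma,\\1,&\alpha,\beta,\gamma\text{ form a triangle},\\0,&\text{otherwise.}\end{cases} \tag{7.3}$$
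For the scalar channel, $q_P(r):=2\psi_P'(r)=\mathbb E_re_{12}$. By (7.1) and (7.3), $q_P(0)=0$, $q_P'(0)=1$ and $q_P''(0)=\kappa^2-2$. The derivatives $q_P'$ and $q_P'''$ are bounded. This proves (2.1).

### 7.2. A chain of models

We consider independent coordinates $x_i\sim P_i$, with third moments $\kappa_i$, observed through the kernel $N\xi(R)$, where
$$\xi(q)=hq+\frac{\theta^2}2q^2+\frac\mu6q^3 .$$
Unless stated otherwise, $h=0$. Let $P^\circ$ be the two-point law with the same first three moments as $P$. It is supported on the roots of $X^2=\kappa X+1$. Define models $\mathcal M_0,\dots,\mathcal M_{2N}$ as follows, for $0\le l\le N$.

- In $\mathcal M_l$, the first $l$ coordinates have law $P^\circ$, the others have law $P$, and $\mu=0$.
- In $\mathcal M_{N+l}$, the first $l$ coordinates are standard Gaussian, the others have law $P^\circ$, and $\mu=\kappa^2l/N$.

Thus $\mathcal M_0$ is (1.1), and along the whole chain
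$$\mu+\frac1N\sum_i\kappa_i^2=\kappa^2. \tag{7.4}$$
Put $\bar\psi=\frac1N\sum_i\psi_{P_i}$ and $V(q)=\bar\psi(q+\mu q^2/2)-q^2/4-\mu q^3/6$.

**Lemma 7.2.** *If $\kappa^2<2$, there is $c>0$ such that $V(q)\le-cq^3$ on $[0,1]$ in $\mathcal M_N,\dots,\mathcal M_{2N}$. In particular $P^\circ$ satisfies Assumption 2.1. Under that assumption on $P$, the bound holds along the whole chain.*

*Proof.* By (2.1) and (7.4), $V(q)=-\frac{2-\kappa^2}{12}q^3+O(q^4)$ uniformly along the chain. For the first claim it therefore suffices to show that $V$ is nonincreasing. The last claim then follows, because in the first half of the chain $V$ is a convex combination of $\psi_P(q)-q^2/4$ and $\psi_{P^\circ}(q)-q^2/4$.

We first show that $q_{P^\circ}(r)\le\tanh r$. In the scalar channel, the posterior mean $m$ and variance $v=1+\kappa m-m^2$ satisfy $dm=v\,d\widetilde B$. Put $u=\mathbb Ev=1-q_{P^\circ}$ and $U=\mathbb Ev^2=-u'$. Itô's formula, the identity $(\kappa-2m)^2=\kappa^2+4-4v$, and the Cauchy–Schwarz inequality give
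$$U'=(\kappa^2+4)U-6\,\mathbb Ev^3\le6U-6U^2/u .$$
Hence $Uu^{-6}-\frac65u^{-5}$ is nonincreasing. It starts at $-\frac15$, so $U\le\frac65u-\frac15u^6\le2u-u^2$. This says $q_{P^\circ}'\le1-q_{P^\circ}^2$, which gives the bound.

Now let $s=l/N$, $\alpha=\tanh r$ and $\beta=r/(1+r)$. The Gaussian prior has $q(r)=\beta$, so $\bar q:=2\bar\psi'(r)\le(1-s)\alpha+s\beta$. We use the convexity of the square and the relations
$$r-\alpha\ge\alpha^3/3,\qquad r-\beta-\beta^2=r\beta^2,\qquad \beta\ge\alpha/t,\quad\text{where } t=1+\alpha.$$
They give
$$r-\bar q-s\bar q^2\ge(1-s)(r-\alpha)+sr\beta^2-s(1-s)(\alpha^2-\beta^2)\ge\frac{\alpha^3}{t^2}\Bigl[(1-s)\Bigl(\frac{t^2}3-st\Bigr)+s^2\Bigr]\ge0,$$
since $t^2/3-st+s^2\ge0$. As $\mu\le2s$, we get $\bar q+\mu\bar q^2/2\le r$. At $r=q+\mu q^2/2$ this means $\bar q\le q$. Hence $V'(q)=\frac12(1+\mu q)(\bar q-q)\le0$. ∎

For the rest of this appendix Assumption 2.1 is in force.

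### 7.3. A rough bound on the overlap

**Lemma 7.3.** *Uniformly along the chain and in $0\le h\le2\delta^2$, the probability that $|R_{12}|>N^{-1/90}$ is negligible.*

*Proof.* We write $\lesssim$ for inequalities up to a factor $N^{o(1)}$.

**Step 1: truncation.** Choose $L=N^{o(1)}$ such that $\mathbb P(|x_i|>L)$ is negligible, and condition each $P_i$ on $[-L,L]$. On the event that both replicas lie in $[-L,L]^N$, Bayes' formula shows that their original law is dominated by their law in the truncated model. So we may work in the truncated model.

On bounded intervals, truncation increases $\psi_{P_i}$ by at most a negligible amount. Indeed, it multiplies the scalar likelihood ratio $Z$ of the output $Y$ by at most $1/\mathbb P(|x_i|\le L)$, and $-r/2\le\log Z\le Y^2/2$. Second moments also change negligibly.

For a polynomial $\zeta$ of degree at most three with bounded nonnegative coefficients, let $\ell_\zeta(x')$ be the likelihood ratio, against pure noise, of the channel with kernel $N\zeta(R)$. For $|s|\le1$ put
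$$\Lambda(\zeta,s)=\frac1N\log\int\ell_\zeta(x')\,e^{s\,x\cdot x'}\prod_iP_i(dx_i').$$
This is $CL^3N^{-1/2}$-Lipschitz in the Gaussian noise, and changing one $x_i$ changes it by at most $CL^6/N$. Hence $\Lambda-\mathbb E\Lambda$ is sub-Gaussian at a scale $\lesssim N^{-1/2}$.

**Step 2: concentration of the overlap for most fields.** Add to such a channel a linear one with kernel $rNR$, realized as a path in $r$. Let $m_r$ and $\Sigma_r$ be the posterior mean and covariance of $x/\sqrt N$, and let $q(r)=\mathbb ER_{12}=\mathbb E|m_r|^2$. We claim that on any bounded interval
$$\int\mathbb E|R_{12}-q(r)|\,dr\lesssim N^{-1/6}. \tag{7.5}$$
By (7.2) and Step 1, the standard deviation of $\delta^{-1}\int_r^{r+\delta}|m_u|^2du$ is $\lesssim N^{-1/2}/\delta=N^{-1/6}$. Since $m$ is a martingale, for $r\le u\le r+\delta$,
$$\mathbb E\bigl||m_u|^2-|m_r|^2\bigr|\le2L\,\bigl(q(r+\delta)-q(r)\bigr)^{1/2}.$$
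The integral of the right side in $r$ is $\lesssim\delta^{1/2}$. This proves (7.5) with $|m_r|^2$ in place of $R_{12}$. Finally,
$$\langle(R_{12}-|m_r|^2)^2\rangle=2m_r^{\mathsf T}\Sigma_rm_r+\|\Sigma_r\|^2\le3L^2\|\Sigma_r\|,$$
and (7.1) gives $q'(r)=N\,\mathbb E\|\Sigma_r\|^2$. Integrating in $r$ proves (7.5).

**Step 3: the free energy.** For $0\le h\le1$ let $\Psi(h)=\mathbb E\Lambda(\xi,0)$. This is nonnegative, being a normalized divergence. We claim that
$$\Psi(h)\lesssim h^{3/2}+N^{-1/12}. \tag{7.6}$$
We use the adaptive interpolation of Barbier and Macris [6]. Let $\varphi(t,r)$ and $q(t,r)$ be the values of $\mathbb E\Lambda(\zeta,0)$ and $\mathbb ER_{12}$ for $\zeta(R)=(1-t)\xi(R)+rR$. Solve
$$\dot r_t=\xi'(q_t),\qquad q_t=q(t,r_t),\qquad r_0=\varepsilon\in[0,N^{-1/12}].$$
Then $\frac d{dt}\varphi(t,r_t)=\frac12\bigl(q_t\xi'(q_t)-\mathbb E\xi(R_{12})\bigr)$.

Since $q\ge0$ and $\partial_rq\ge0$, we have $\partial r_t/\partial\varepsilon\ge1$. After averaging over $\varepsilon$, (7.5) therefore lets us replace $\mathbb E\xi(R_{12})$ by $\xi(q_t)$ at a cost $\lesssim N^{-1/12}$. At $t=1$ the coordinates decouple, and convexity gives
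$$\varphi(1,r_1)\le\int_0^1\bar\psi(\xi'(q_t))\,dt+O(N^{-1/12}).$$
Also $\Psi(h)\le\varphi(0,\varepsilon)$, and $q_t\le1$ up to a negligible error. Thus
$$\Psi(h)\le\max_{0\le q\le1}\Bigl[\bar\psi(\xi'(q))-\tfrac12\bigl(q\xi'(q)-\xi(q)\bigr)\Bigr]+N^{-1/12+o(1)}.$$
Because $\bar\psi'(r)\le Cr$, the bracket is at most $V(q)+Ch(q+h)+C\delta$. Lemma 7.2 now gives (7.6).

**Step 4: the tail.** Let $h\le2\delta^2$, $h_1=N^{-1/18}$, and $Y=\sqrt{h_1}\,x+g$ with a new Gaussian vector $g$. Let $\langle\cdot\rangle$ average $x'$ over the posterior at field $h$. For each real $\alpha$, the function $\langle e^{\alpha x'\cdot Y-\alpha^2|x'|^2/2}\rangle$ of $Y$ is a probability density with respect to the standard Gaussian law. For $\alpha=\sqrt{h_1}$ it is the true conditional density of $Y$. Gibbs' inequality, followed by Jensen's inequality in $g$, gives
$$\Psi(h+h_1)-\Psi(h)\ge\frac1N\mathbb E\log\bigl\langle e^{\alpha x'\cdot Y-\alpha^2|x'|^2/2}\bigr\rangle\ge\frac1N\mathbb E\log\bigl\langle e^{\alpha\sqrt{h_1}\,x'\cdot x}\bigr\rangle-\frac{\alpha^2L^2}2 .$$
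Take $\alpha=\pm h_1^{3/4}$ and $s=\pm h_1^{5/4}$. By (7.6) and Step 1, outside an event of negligible probability,
$$\frac1N\log\langle e^{s\,x'\cdot x}\rangle=\Lambda(\xi,s)-\Lambda(\xi,0)\lesssim h_1^{3/2}.$$
By Markov's inequality, the posterior mass of $\{|x'\cdot x|>Nh_1^{1/5}\}$ is then at most $2\exp\bigl(N^{1+o(1)}h_1^{3/2}-Nh_1^{29/20}\bigr)$. This is negligible, and $h_1^{1/5}=N^{-1/90}$. ∎

### 7.4. Sharp moment bounds

We return to the untruncated priors. Fix a coordinate $i$ and write
$$e_{ab}=x_i^ax_i^b,\qquad S_{ab}=R_{ab}-e_{ab}/N.$$
Then $N\xi(R)=N\xi(S)+\Gamma$, where
$$\Gamma=\xi'(S)\,e+\frac{\xi''(S)}{2N}\,e^2+\frac{\mu}{6N^2}\,e^3 \tag{7.7}$$
is a kernel. Let $\mathbb E_t$ correspond to the kernel $N\xi(S)+t\Gamma$, so that $\mathbb E_1=\mathbb E$. Under $\mathbb E_0$ the $x_i^a$ are i.i.d. with law $P_i$. They are independent of the array $S$, whose law does not involve $P_i$.

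A *term of weight $w$* is a product of a bounded coefficient, a monomial in the $x_i^a$, and $w$ factors, each equal to $\delta$ or to some $S_{ab}$ with $a\neq b$. Thus $\theta^2-1$, $h\le2\delta^2$ and $1/N$ have weights $1$, $2$ and $3$. The kernel $\Gamma$ equals $Se$ plus terms of weight at least $2$. It also equals $\xi'(S)e$ plus terms of weight at least $3$.

**Proposition 7.4.** *For every even $p$, we have $\mathbb EQ_{12}^p\le C_p$ uniformly along the chain.*

*Proof.* Let $p=k+2\ge4$, let $0\le h\le2\delta^2$, and put $\rho=\delta+(\mathbb ER_{12}^p)^{1/p}$. For even $w\ge p$ and $0\le t\le1$, Lemmas 7.1(i) and 7.3 give
$$\mathbb E_tS_{12}^w\le\mathbb E_1S_{12}^w\le C\bigl(\mathbb ER_{12}^w+N^{-w}\bigr)\le CN^{-(w-p)/90}\rho^p. \tag{7.8}$$
By Cauchy–Schwarz, the final bound also holds for $\mathbb E_t|S_{12}|^w$ with $w>p$ odd. A monomial in the $x_i^a$ is at most $N^{o(1)}$ outside an event of negligible probability. Hölder's inequality then shows that *every term of weight greater than $p$ has absolute expectation $o(\rho^p)$*, uniformly in $t$, $i$, $h$ and the model.

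**Step 1: the cavity identity.** Expand $\mathbb E_t[e_{12}S_{12}^k]$ to second order at $t=0$. The third derivative has weight at least $p+1$. By (7.3), the value at $0$ vanishes. Up to $o(\rho^p)$, the first two derivatives at $0$ are
$$\mathbb E_0\bigl[S_{12}^k\,\xi'(S_{12})\bigr]\qquad\text{and}\qquad\mathbb E_0\bigl[\kappa_i^2S_{12}^{k+2}-2S_{12}^kS_{13}S_{23}\bigr].$$
The two triangles come from the terms $-\Gamma_{13}$ and $-\Gamma_{23}$ of $\mathcal D_2\Gamma$. Hence
$$\mathbb E[e_{12}S_{12}^k]=\mathbb E_0\Bigl[hS_{12}^k+\theta^2S_{12}^{k+1}+\frac{\mu+\kappa_i^2}2S_{12}^{k+2}-S_{12}^kS_{13}S_{23}\Bigr]+o(\rho^p).$$

Each term $F$ on the right has weight at least $p-1$ and does not involve $x_i$. In $\mathbb E_0[F\,\mathcal D_n\Gamma]$ the contribution of $\xi'(S)e$ vanishes, so $\mathbb E_1F-\mathbb E_0F=o(\rho^p)$. Replacing $S$ by $R$ in $F$ also costs $o(\rho^p)$.

On the left, expanding $R_{12}^k$ and passing from $\mathbb E_1$ to $\mathbb E_0$ in the term of weight $p$ gives
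$$\mathbb E[e_{12}R_{12}^k]=\mathbb E[e_{12}S_{12}^k]+\frac kN\,\mathbb E_0S_{12}^{k-1}+o(\rho^p).$$
The average of $e_{12}$ over $i$ is $R_{12}$. Averaging and using (7.4), we find
$$\mathbb E[R_{12}^kR_{13}R_{23}]\le\frac{\kappa^2}2\,\mathbb ER_{12}^p+C\delta\rho^{p-1}+o(\rho^p). \tag{7.9}$$

**Step 2: a tensor inequality.** Let $M_j=\langle(x/\sqrt N)^{\otimes j}\rangle$, $m=M_1$, and $\Delta=\|M_p-M_{p-1}\otimes m\|$. Then $\langle R_{12}^j\rangle=\|M_j\|^2$. Write $M_{p-1}m$ for the contraction of one index with $m$. Jensen's inequality in $x^3$ gives
$$\langle R_{12}^kR_{13}R_{23}\rangle\ge\|M_{p-1}m\|^2 .$$
Since $M_p$ is symmetric, $\|M_{p-1}\otimes m-m\otimes M_{p-1}\|\le2\Delta$. Contracting the last index with $m/|m|$ shows that $|m|\,\|M_{p-1}\|\le\|M_{p-1}m\|+2\Delta$, which is also trivially true if $m=0$. Therefore
$$\|M_p\|\le\|M_{p-1}m\|+3\Delta .$$
By (7.1),
$$\partial_h\mathbb ER_{12}^{p-1}=N\,\mathbb E\bigl[R_{12}^{p-1}(R_{12}-2R_{13}+R_{34})\bigr]=N\,\mathbb E\Delta^2.$$
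So for every $\varepsilon>0$,
$$\mathbb ER_{12}^p\le(1+\varepsilon)\,\mathbb E[R_{12}^kR_{13}R_{23}]+\frac{C_\varepsilon}N\,\partial_h\mathbb ER_{12}^{p-1}. \tag{7.10}$$

**Step 3: the differential inequality.** Choose $\varepsilon$ with $(1+\varepsilon)\kappa^2<2$. Then (7.9), (7.10) and Young's inequality give
$$\mathbb ER_{12}^p\le C\bigl(\delta^p+N^{-1}\partial_h\mathbb ER_{12}^{p-1}\bigr).$$
Let $\phi(u)\ge0$ be the value of $\mathbb EQ_{12}^{p-1}$ at $h=u\delta^2$, and let $\gamma=p/(p-1)>1$. The function $\phi$ is nondecreasing, and
$$\phi(u)^\gamma\le\mathbb EQ_{12}^p\big|_{h=u\delta^2}\le C\bigl(1+\phi'(u)\bigr),\qquad0\le u\le2 .$$
If $\phi(1)^\gamma\ge2C$, then $\phi'\ge\phi^\gamma/(2C)$ on $[1,2]$. Integrating gives $\phi(1)^{1-\gamma}\ge(\gamma-1)/(2C)$. In either case $\phi(1)$ is bounded. By monotonicity in $h$,
$$\mathbb EQ_{12}^p\big|_{h=0}\le\int_0^1C\bigl(1+\phi'(u)\bigr)\,du\le C\bigl(1+\phi(1)\bigr).\qquad∎$$

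### 7.5. Exchanging skewness for a tensor observation

**Proposition 7.5.** *Let $F$ be a smooth function of $(Q_{ab})_{a<b\le n}$, bounded together with its first two derivatives. Its expectations in $\mathcal M_0$ and $\mathcal M_{2N}$ differ by $O(N^{-1/3})$.*

*Proof.* We show that each of the $2N$ steps costs $O(\delta^4)$. In each step we first change the law of one coordinate $i$, and then raise $\mu$ if required. The intermediate model has less data than the next model of the chain, so Proposition 7.4 applies to it too. By (7.8) and Hölder's inequality, a term of weight $w$ now has absolute expectation $O(\delta^w)$.

Since $Q=S/\delta+\delta^2e$, we have
$$\mathbb EF(Q)=\mathbb E_1F(S/\delta)+\delta^2\sum_{a<b}\mathbb E_1\bigl[e_{ab}\,\partial_{ab}F(S/\delta)\bigr]+O(\delta^4).$$
A first-order expansion in $t$ shows that the second term is
$$\delta^2\sum_{a<b}\mathbb E_0\bigl[\xi'(S_{ab})\,\partial_{ab}F(S/\delta)\bigr]+O(\delta^4).$$
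Its main part does not involve $P_i$.

Expand the first term to third order in $t$. The remainder is $O(\delta^4)$. By (7.7), up to $O(\delta^4)$, the derivatives of orders $0$, $1$ and $2$ involve only the first two moments of $x_i$. The third derivative is
$$\mathbb E_0\bigl[F(S/\delta)\,\mathcal D_n(Se)\,\mathcal D_{n+2}(Se)\,\mathcal D_{n+4}(Se)\bigr]+O(\delta^4).$$
By (7.3), the law $P_i$ enters only when the same pair is chosen in all three factors. A pair occurring in $\mathcal D_n$ has coefficient $+1$ in both $\mathcal D_{n+2}$ and $\mathcal D_{n+4}$. Hence
$$\mathbb EF(Q)=I+\frac{\kappa_i^2}{6N}\,J+O(\delta^4),\qquad J=\mathbb E_0\bigl[F(S/\delta)\,\mathcal D_n\bigl((S/\delta)^3\bigr)\bigr],$$
where $I$ and $J$ do not depend on $P_i$. Moreover $J=\mathbb E[F(Q)\,\mathcal D_n(Q^3)]+O(\delta)$.

In the first half of the chain $\kappa_i$ does not change, so the step costs $O(\delta^4)$. In the second half, making $x_i$ Gaussian changes $\mathbb EF$ by $-\kappa^2J/(6N)+O(\delta^4)$. The cubic part of the kernel is $\mu Q^3/6$. So $\partial_\mu\mathbb EF=\frac16\mathbb E[F\,\mathcal D_n(Q^3)]$, and $\partial_\mu^2\mathbb EF$ is bounded. Raising $\mu$ by $\kappa^2/N$ therefore changes $\mathbb EF$ by $\kappa^2J/(6N)+O(\delta^4)$. The two changes cancel. ∎

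## 8. Appendix B: Passage to the limit

### 8.1. Eigenvalues and projections

In Sections 8.1 and 8.2, $x$ is any random vector independent of $W$ such that $N^{1/3}(|x|^2/N-1)\to0$ in probability. Put
$$v=\sqrt{\theta/N}\,x,\qquad y_j^N=N^{1/6}\,u_j\cdot v=\sqrt\theta\,z_j,\qquad\tau_N=N^{1/3}(|v|^2-1).$$
Then $A=vv^{\mathsf T}+W$, $|y^N|^2=N^{1/3}+\tau_N$, and $\tau_N\to\tau$ in probability.

The next lemma is essentially contained in [9] and [4]. We include the short proof of the joint form that we need.

**Lemma 8.1.** *The sequence $(\mathfrak b_j^N,z_j)_j$ converges to $(\mathfrak b_j,y_j)_j$ in finite-dimensional distributions.*

*Proof.* Let $G(\lambda)=v^{\mathsf T}(\lambda-W)^{-1}v$. Then $v^{\mathsf T}(\lambda-A)^{-1}v=G/(1-G)$. Comparing poles and residues gives $G(\lambda_j)=1$ and $(u_j\cdot v)^2=1/|G'(\lambda_j)|$. By the rotation invariance of $W$, we may write
$$G(2+N^{-2/3}w)=\gamma_N\bigl(1+N^{-1/3}\mathcal G_N(w)\bigr),\qquad\gamma_N=\frac{N|v|^2}{\sum_{j\le N}\chi_j^2}.$$
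Thus $\mathcal G_N(\mathfrak b_j^N)=N^{1/3}(\gamma_N^{-1}-1)\to-\tau$ in probability, and $(y_j^N)^{-2}=\gamma_N|\mathcal G_N'(\mathfrak b_j^N)|$. The roots interlace with the poles, and $\mathcal G$ is strictly decreasing between poles. The coupling quoted in Section 4.1 therefore gives convergence of the roots and of the derivatives there. The signs are independent and fair by construction. ∎

### 8.2. Rotation-invariant priors

Write $Q_{ab}^J=\sum_{j\le J}z_j^az_j^b$.

**Lemma 8.2.** *Suppose that the law of $x$ is rotation invariant and that only $A$ is observed.*

1. *For each $K$, the posterior law of $(z_1,\dots,z_K)$ converges in distribution to the law of $(y_1,\dots,y_K)$ given $\mathfrak b$, as a random measure in the total variation norm.*
2. *For each $\varepsilon>0$, $\lim_J\limsup_N\mathbb P(|Q_{12}-Q_{12}^J|>\varepsilon)=0$.*
3. *Almost surely, $\sum_jy_j^2=\infty$.*

*Proof.* By Skorokhod's theorem, assume that $\mathfrak b_j^N\to\mathfrak b_j$ almost surely for all $j$. Put $w_N=\mathfrak b_1^N+1$ and
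$$\sigma_j^N=\frac1{w_N-\mathfrak b_j^N},\qquad\sigma_j=\frac1{\mathfrak b_1+1-\mathfrak b_j},\qquad s_N(w)=\sum_{j\le N}\frac1{w-\mathfrak b_j^N}-N^{1/3},$$
with $\sigma^N_j=0$ for $j>N$. By interlacing and the growth of the $\mathfrak a_j$, we have $\sum_j\sigma_j^2<\infty$ and $\sum_j\sigma_j=\infty$.

**Step 1.** We show that, in probability, $\sigma^N\to\sigma$ in $\ell^2$ and $s_N(w_N)\to s$, where $s$ is a function of $\mathfrak b$ alone. Following Aizenman and Warzel [2] and [9], we fix the additive constant of $s_N$ by its values high on the imaginary axis.

The local law [8, Theorem 1.1 and Remark 1.3] states that the empirical Stieltjes transform of $W$ at $2+\mathrm it$ is within $C/(Nt)$ in $L^2$ of the semicircle transform, for $0<t\le t_0$. By interlacing, passing from $W$ to $A$ changes $s_N(\mathrm i\eta)$ by at most $\pi/\eta$. Hence for each $\eta\ge1$,
$$\limsup_N\mathbb E\bigl|s_N(\mathrm i\eta)+\sqrt{\mathrm i\eta}\bigr|^2\le C\eta^{-2}. \tag{8.1}$$
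It follows that
$$\limsup_N\mathbb E\sum_{j:\,|\mathfrak b_j^N|>\eta}|\mathfrak b_j^N|^{-2}\le\frac2\eta\limsup_N\mathbb E\,|\operatorname{Im}s_N(\mathrm i\eta)|\le C\eta^{-1/2}.$$
This tail bound proves the convergence in $\ell^2$. It also allows termwise passage to the limit in
$$s_N(w_N)-s_N(\mathrm i\eta)=\sum_j\frac{\mathrm i\eta-w_N}{(w_N-\mathfrak b_j^N)(\mathrm i\eta-\mathfrak b_j^N)}.$$
Call the limit $D_\eta(\mathfrak b)$. By (8.1), $s_N(w_N)$ is Cauchy in probability. Its limit $s$ is the limit in probability of $D_\eta(\mathfrak b)-\sqrt{\mathrm i\eta}$ as $\eta\to\infty$, so it is a function of $\mathfrak b$.

**Step 2.** Let $g_j$ be new independent standard Gaussians. Given the eigenvalues, let $p_K^N$ be the density of
$$\sum_{j>K}\sigma_j^Ng_j^2-N^{1/3}=s_N(w_N)-\sum_{j\le K}\sigma_j^N+\sum_{j>K}\sigma_j^N(g_j^2-1).$$
Define $p_K$ by the right side, with $s$ and $\sigma$ in place of $s_N(w_N)$ and $\sigma^N$. By Step 1 the characteristic functions converge. At frequency $t$ they are bounded by $(1+4t^2(\sigma_{K+3}^N)^2)^{-3/4}$. Fourier inversion gives $p_K^N\to p_K$ uniformly, in probability, and these densities are continuous.

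The density $p_0$ is everywhere positive. Indeed, $\sum_{j\le3}\sigma_jg_j^2$ has a bounded continuous density that is positive on $(0,\infty)$. The rest of the sum has support unbounded below, because $\sum_j\sigma_j=\infty$.

**Step 3.** The likelihood of $v$ is proportional to $\exp(\frac N2v^{\mathsf T}Av-\frac N4|v|^4)$. This equals $\exp(\frac12\sum_j\mathfrak b_j^N(y_j^N)^2)$ times a function of $|v|$. Given the data and $\tau_N=t$, the vector $y^N$ therefore has the law $\bigotimes_j\mathcal N(0,\sigma_j^N)$ conditioned on $|y^N|^2=N^{1/3}+t$. Its first $K$ coordinates have density
$$\frac{p_K^N\bigl(t-\sum_{j\le K}y_j^2\bigr)}{p_0^N(t)} \tag{8.2}$$
with respect to $\bigotimes_{j\le K}\mathcal N(0,\sigma_j^N)$.

The posterior law of $\tau_N$ depends only on the eigenvalues, and it concentrates at $\tau$ in probability. By Step 2 and Scheffé's lemma, the posterior law of $(y_j^N)_{j\le K}$ converges in total variation, in probability, to a measure $\nu_{\mathfrak b}$ determined by $\mathfrak b$. The same holds for $(z_j)_{j\le K}$, since $\theta\to1$.

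For bounded continuous $F_1$ and $F_2$, with $F_1$ depending on finitely many coordinates, Lemma 8.1 now gives
$$\mathbb E\Bigl[F_1(\mathfrak b)\int F_2\,d\nu_{\mathfrak b}\Bigr]=\lim_N\mathbb E\bigl[F_1(\mathfrak b^N)F_2(z_1,\dots,z_K)\bigr]=\mathbb E\bigl[F_1(\mathfrak b)F_2(y_1,\dots,y_K)\bigr].$$
So $\nu_{\mathfrak b}$ is the conditional law, which proves (1).

**Step 4.** The density of $\sigma_1^Ng_1^2+\sigma_2^Ng_2^2$ is at most $(4\sigma_1^N\sigma_2^N)^{-1/2}$. Hence, given the data and $\tau_N=t$ with $|t-\tau|\le1$, the law of $(y_j^N)_{j\ge3}$ is at most $C_N\bigotimes_{j\ge3}\mathcal N(0,\sigma_j^N)$. The random constants $C_N$ are tight by Step 2.

For two replicas with such values of $t$, and $J\ge2$, the conditional second moment of $\theta(Q_{12}-Q_{12}^J)$ is then at most $C_N^2\sum_{j>J}(\sigma_j^N)^2$. With Step 1 this proves (2). The domination passes to the limit, and $\sum_j\sigma_jg_j^2=\infty$ almost surely. This proves (3). ∎

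**Proposition 8.3.** *Suppose that the law of $x$ is rotation invariant. Observe $A$ and a channel with kernel $\kappa^2Q^3/6$, and assume that $\sup_N\mathbb EQ_{12}^p<\infty$ for all even $p$. Then the series $\mathcal Q_{ab}$ converge in every $L^p$, and $(Q_{ab})\to(\mathcal Q_{ab})$ in finite-dimensional distributions and with all moments.*

*Proof.* Realize the channel as $\frac{\kappa}{\sqrt6N}x^{\otimes3}$ plus standard Gaussian noise. In the eigenbasis of $A$, its entries are
$$T^N_{jlm}=\frac\kappa{\sqrt6}z_jz_lz_m+g_{jlm},$$
with standard Gaussian noise independent of $A$ and $x$. Let $\mathbb E_K$ refer to replicas given $A$ and the entries with $j,l,m\le K$.

The quantity $\langle(\sum_{j\in I}z_j^1z_j^2)^p\rangle$ is the squared norm of a coordinate projection of $\langle z^{\otimes p}\rangle$, so it increases with the set $I$. Hence the moments of $Q_{12}^J$ and $Q_{12}-Q_{12}^J$ are bounded uniformly in $J$ and $N$. By Lemma 7.1(i), this remains true when part of $T^N$ is withheld.

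**Step 1: the tail stays small.** Let $\ell$ be the likelihood ratio of $T^N$ against pure noise, and let $Z$ be its posterior average given $A$. Let $\mathbb P_0$ be the law of $(A,x^1,x^2)$ when only $A$ is observed. The law of $(A,x^1,x^2,T^N)$ has density $\ell(x^1)\ell(x^2)/Z$ with respect to the product of $\mathbb P_0$ and pure noise.

We have $\mathbb P(Z<\varepsilon)\le\varepsilon$, and the noise average of $\ell(x^1)\ell(x^2)$ is $e^{\kappa^2Q_{12}^3/6}$. So for every event $\mathcal E$ determined by $(A,x^1,x^2)$ and every $M>0$,
$$\mathbb P(\mathcal E)\le\varepsilon+\mathbb P(|Q_{12}|>M)+\varepsilon^{-1}e^{\kappa^2M^3/6}\,\mathbb P_0(\mathcal E).$$
With Lemma 8.2(2) and the moment bounds, this gives
$$\varepsilon_J^2:=\limsup_N\mathbb E(Q_{12}-Q_{12}^J)^2\longrightarrow0\qquad\text{as }J\to\infty. \tag{8.3}$$

**Step 2: truncating the tensor.** Let $F$ be a bounded continuous function of the first $J$ coordinates of $n$ replicas, and let $K\ge J$. The withheld entries form a channel with kernel $\frac{\kappa^2}6(Q^3-(Q^K)^3)$. By Lemma 7.1 and Cauchy–Schwarz,
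$$\limsup_N|\mathbb EF-\mathbb E_KF|\le C\varepsilon_K.$$

**Step 3: the limit.** For a fixed channel, the law of $n$ replicas is Lipschitz in the prior for the total variation norm. Indeed, the expected distance between the two posteriors is at most twice the distance between the priors. Apply this conditionally on $A$. By Lemma 8.2(1), $\mathbb E_KF$ converges as $N\to\infty$ to the expectation of $F$ for replicas of $y$ given $\mathfrak b$ and $(T_{jlm})_{j,l,m\le K}$.

Now let $K\to\infty$ and use martingale convergence. Together with Step 2, this gives
$$(z_j^a)_{j\le J,\,a\le n}\longrightarrow(y_j^a)_{j\le J,\,a\le n}\quad\text{in distribution.}$$
By Fatou's lemma, the partial sums of $\sum_jy_j^1y_j^2$ are bounded in every $L^p$, and
$$\mathbb E\Bigl(\sum_{J<j\le J'}y_j^1y_j^2\Bigr)^2\le\varepsilon_J^2.$$
So the series converges in every $L^p$. The convergence of $(Q_{ab})$ follows from (8.3), and that of the moments from uniform integrability. ∎

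### 8.3. Proofs of the main results

*Proof of Theorem 4.3.* The model $\mathcal M_{2N}$ has a Gaussian prior and $\mu=\kappa^2$. By Proposition 7.4 it satisfies the hypotheses of Proposition 8.3. Proposition 7.5 transfers the convergence in distribution to $\mathcal M_0$. Proposition 7.4 gives the convergence of moments. ∎

*Proof of Proposition 4.2.* The convergence of the series follows from the preceding argument with $P=P^\circ$. Changing the sign of $\kappa$ amounts to replacing $T$ by $-T$. Writing $y_{\le J}=(y_1,\dots,y_J)$, we have
$$\mathfrak m_k(\tau,\kappa)=\lim_J\mathbb E\bigl\|\mathbb E[y_{\le J}^{\otimes k}\mid\mathfrak b,T]\bigr\|^2=\sum_{j_1,\dots,j_k}\mathbb E\Bigl[\mathbb E[y_{j_1}\cdots y_{j_k}\mid\mathfrak b,T]^2\Bigr]. \tag{8.4}$$
The claims at $\kappa=0$ follow from the symmetry $y\mapsto-y$ and from $y_1\ne0$.

Let $\kappa^2<\tilde\kappa^2<2$. The experiment at $\tilde\kappa$ is equivalent to the one at $\kappa$ together with an observation $T'=cy^{\otimes3}+g'$. Here $g'$ is independent noise and $6c^2=\tilde\kappa^2-\kappa^2$. So no term of (8.4) decreases.

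Suppose that the two sums are equal. Then for each monomial $F$ of degree $k$ in $y_{\le J}$, observing $(T'_{jlm})_{j,l,m\le J}$ does not change the conditional mean $\bar F=\mathbb E[F\mid\mathfrak b,T]$. Let $\nu$ be the law of $y_{\le J}$ given $(\mathfrak b,T)$. By Bayes' formula, the image of the signed measure $(F-\bar F)\,d\nu$ under $y\mapsto cy^{\otimes3}$ has zero convolution with the Gaussian density.

Gaussian convolution is injective, and so is the map $y\mapsto cy^{\otimes3}$. Hence $F=\bar F$ almost surely, and $y_{\le J}^{\otimes k}$ is a function of $(\mathfrak b,T)$. It follows that
$$(y^1_{\le J}\cdot y^2_{\le J})^k=|y^1_{\le J}|^{2k}.$$
The right side tends to infinity by Lemma 8.2(3). This contradicts the convergence of $\mathcal Q_{12}$. ∎

It remains to analyze the statistic of Procedure 3.1. Let $\operatorname{Sym}$ denote the symmetrization of tensors, and let $T_{\le K}=(T_{jlm})_{j,l,m\le K}$.

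**Lemma 8.4.** *In the model (1.1), for each fixed $K$,*
$$\bigl(\mathfrak b^N_{\le K},\,z_{\le K},\,\widehat T\bigr)\longrightarrow\bigl(\mathfrak b_{\le K},\,y_{\le K},\,\operatorname{Sym}T_{\le K}\bigr)\quad\text{in distribution.}$$

*Proof.* Let $U=(u_1,\dots,u_K)$ and $c=U^{\mathsf T}x/|x|$. Let $\Pi$ be the orthogonal projection onto $x^\perp$. Given $x$, the law of $A$ is invariant under the orthogonal maps that fix $x$. So we may write
$$U=\frac{x}{|x|}\,c^{\mathsf T}+\Pi G\,(G^{\mathsf T}\Pi G)^{-1/2}(I-cc^{\mathsf T})^{1/2},$$
where $G$ is an $N\times K$ standard Gaussian matrix independent of $(x,\mathfrak b^N,c)$. Denote its rows by $g_i$. Since $G^{\mathsf T}x/|x|^2=O_{\mathbb P}(N^{-1/2})$, the rows of $\sqrt NU$ are
$$w_i=Dg_i+x_id,\qquad D=I+o_{\mathbb P}(1),\qquad d=N^{-1/6}\bigl(z_{\le K}+o_{\mathbb P}(1)\bigr),$$
with $D$ and $d$ not depending on $i$.

Expand $H(w_i)-H(g_i)-x_i^3d^{\otimes3}$ as a polynomial in $(g_i,x_i)$. Its coefficients are $o_{\mathbb P}(1)$. Each of its monomials is odd in $g_i$ or linear in $x_i$, so it is centered and its sum over $i$ is $O_{\mathbb P}(\sqrt N)$. By the law of large numbers for $x_i^3$,
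$$\widehat T=\frac1{\sqrt{6N}}\sum_iH(g_i)+\frac\kappa{\sqrt6}\,z_{\le K}^{\otimes3}+o_{\mathbb P}(1).$$
The Hermite tensor $H(g_i)$ is centered with covariance $6\operatorname{Sym}$. The central limit theorem and Lemma 8.1 complete the proof. ∎

*Proof of Theorem 4.5.* (1) The array $T-\operatorname{Sym}T$ is independent of $(\mathfrak b,y,\operatorname{Sym}T)$. By (8.4) and martingale convergence,
$$\mathbb E\bigl\|\mathbb E[y_{\le K}^{\otimes k}\mid\mathfrak b_{\le K},\operatorname{Sym}T_{\le K}]\bigr\|^2\longrightarrow\mathfrak m_k(\tau,\kappa)\qquad\text{as }K\to\infty.$$
Fix a large $K$ and approximate this conditional mean in $L^2$ by a bounded continuous function $f$ of the conditioning variables. We can arrange that
$$\mathbb E\bigl[2f\cdot y_{\le K}^{\otimes k}-\|f\|^2\bigr]\ge\mathfrak m_k(\tau,\kappa)-\varepsilon .$$
For the estimator of Procedure 3.1,
$$N^{k/3}\operatorname{Gain}_k(\widehat X)=\mathbb E\bigl[2f\cdot z_{\le K}^{\otimes k}-\|f\|^2\bigr],$$
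with $f$ evaluated at $(\mathfrak b^N_{\le K},\widehat T)$. For even $p$ we have $(\mathbb Ez_j^p)^2\le\mathbb E\langle z_j^p\rangle^2\le\mathbb EQ_{12}^p\le C_p$. So Lemma 8.4 allows us to pass to the limit.

(2) Let $O$ be an independent Haar orthogonal matrix. An equivariant estimator has the same gain for $(x,A)$ as for $(Ox,OAO^{\mathsf T})$. The posterior mean in the rotated model is equivariant. The largest equivariant gain therefore equals $\mathbb ER_{12}^k$ in the rotated model.

Revealing $O$ gives back the original model. By Lemma 7.1(i) and Proposition 7.4, the rotated model satisfies the moment hypothesis of Proposition 8.3 with no tensor observation. That proposition, with $\kappa=0$, gives the limit $\mathfrak m_k(\tau,0)$. The last assertion follows from the strict monotonicity in Proposition 4.2. ∎
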